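\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Torus}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathsf{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\Qg}{Q_{\mathrm g}}

\begin{document}

\title{Hydrodynamic Limit of the 3-D Boltzmann Equation\\ to Euler Flows with Curved Shock Fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}
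\subjclass[2020]{Primary: 35Q20; Secondary 76L05, 76P05, 35L67}
\keywords{3-D Boltzmann equation, compressible Euler limit, curved shock fronts, shock profiles, Hilbert's sixth problem}

\begin{abstract}
We justify the compressible Euler limit of the hard sphere Boltzmann equation for three-dimensional flows that contain curved shock fronts. The Euler flow is any piecewise smooth solution on the torus whose shocks are smooth closed surfaces with Mach number below an absolute constant $\mathrm{Ma}_*>1$. No symmetry is assumed, and the curvature of the fronts, the size of the smooth part of the flow and the length of the time interval are unrestricted. For well-prepared data the Boltzmann solutions exist on the whole time interval and converge to the Euler flow at the sharp rate $\e^{1/p}$ in $L^p$. Near each point of a front they are described, with a uniform error $O(\e)$, by a planar shock profile. The method of anti-derivatives does not extend directly to curved fronts. We replace it by an energy estimate for the space-time gradient of solutions of the adjoint linearized equation. This estimate reduces to an inequality in the velocity variable at each point, and it needs no spectral stability hypothesis.
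\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the Boltzmann equation at small Knudsen number $\e$,
\begin{equation}\label{be}
\p_tf+v\cdot\nabla_xf=\frac1\e Q(f,f),\qquad f|_{t=0}=f_{\rm in},
\end{equation}
where $x\in\Torus^3$ and $v\in\R^3$. The collision operator is the one for hard spheres,
\[
Q(f,g)=\frac12\int_{\R^3\times\mathbb S^2}|(v-v_*)\cdot\varsigma|\,\big(f'g_*'+f_*'g'-fg_*-f_*g\big)\,dv_*d\varsigma ,
\]
with $v'=v-[(v-v_*)\cdot\varsigma]\varsigma$ and $v_*'=v_*+[(v-v_*)\cdot\varsigma]\varsigma$. Write $\Pi f=\int(1,v,\frac12|v|^2)f\,dv$ for the conserved moments, and let
\[
M[U]=\frac{\rho}{(2\pi\theta)^{3/2}}e^{-\frac{|v-u|^2}{2\theta}},\qquad U=\big(\rho,\ \rho u,\ \tfrac32\rho\theta+\tfrac12\rho|u|^2\big),
\]
be the Maxwellian with moments $U$. As $\e\to0$ one expects that $f\to M[U]$, where $U$ solves the compressible Euler system
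\begin{equation}\label{euler}
\p_tU+\sum_{j=1}^3\p_j\mathcal F_j(U)=0,\qquad \mathcal F_j(U)=\Pi\big(v_jM[U]\big).
\end{equation}
Solutions of \eqref{euler} develop shocks, and in three dimensions these are curved surfaces. We prove the limit in the presence of such surfaces.

\subsection{Literature}
For smooth Euler flows the limit goes back to Nishida \cite{Ni} and Caflisch \cite{Ca}; see also Guo, Jang and Jiang \cite{GJJ}.

The theory with shocks has been developed in one space dimension. Caflisch and Nicolaenko \cite{CN} constructed weak shock profiles, and other constructions are given in \cite{MZ,LY2}. Liu and Yu \cite{LY1} proved that the profiles are positive and are stable under perturbations of zero mass. Yu \cite{Yu2} removed the mass condition. The hydrodynamic limit to one-dimensional piecewise smooth flows with non-interacting weak shocks is due to Yu \cite{Yu1}. Riemann solutions made of several waves were treated by Huang, Wang, Wang and Yang \cite{HWWY}, and recently by Choe, Kang and Kim \cite{CKK}.

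In three dimensions, Deng and Xu \cite{DX} proved the stability of a superposition of two planar Boltzmann shocks on $\R\times\Torus^2$ with $\e=1$. Their work is our starting point. They apply anti-derivatives to the transverse average of the perturbation and the Poincar\'e inequality to the remainder. In the hydrodynamic regime a front extends over $1/\e$ mean free paths, so the Poincar\'e inequality degenerates. Moreover, the normal and the strength of a curved shock vary along the front, so there is no planar wave to perturb.

For viscous regularizations, the one-dimensional theorem of Goodman and Xin \cite{GX} was extended to curved fronts by Gu\`es and Williams \cite{GW} and by Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ1,GMWZ2}. The latter works assume an Evans function condition. They construct degenerate Kreiss symmetrizers for a finite system of ordinary differential equations in the normal variable. For the Boltzmann equation this system is infinite-dimensional, and it is singular at the velocities that travel with the front. Recent results on planar Navier--Stokes shocks in several dimensions are in \cite{HX,CCVW}. To our knowledge, the Euler limit of \eqref{be} has not previously been established for a flow with a curved shock front.

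\subsection{Goal and idea of the proof}
Our main result, Theorem \ref{mt}, is the three-dimensional counterpart of \cite{Yu1}. It says that every piecewise smooth Euler flow with weak, smooth, disjoint shock fronts is a limit of nonnegative solutions of \eqref{be}, for as long as the flow keeps this structure.

We build an ansatz $F$ of high accuracy by matching a Hilbert expansion with a shock layer expansion, as in \cite{GX,GW,Yu1}. The position of the layer is corrected at each order by Majda's linear theory \cite{Ma1}. The main problem is to show that solutions of the equation linearized at $F$ grow at most like a power of $1/\e$, although $\nabla F$ has size $1/\e$.

An estimate for anti-derivatives \cite{Go} is an $H^{-1}$ estimate. By duality it is an $H^1$ estimate for the adjoint equation, and in this form it makes sense for any geometry. For scalar conservation laws, dual estimates of this kind were used by Tadmor \cite{Ta}. We therefore estimate the space-time gradient $\Phi$ of a solution $\phi$ of the adjoint equation. There are three kinds of terms of size $1/\e$ in the layer.

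First, the components of $\Phi$ outside the acoustic mode of the shock are controlled by collisions and by a weight that increases across the layer, as in \cite{Go,KV}. Second, the normal derivative of the acoustic mode has a good sign, because the shock is compressive. Third, there are the tangential derivatives of the acoustic mode. These have no good sign, and they are the specifically multi-dimensional difficulty. Our key observation is that the adjoint equation is itself an algebraic relation among the components of $\Phi$. Its five moments express the third kind of component in terms of the first. The energy estimate then becomes an inequality in $v$ at each fixed $(t,x)$, in which the curvature enters only through bounded terms.

Section \ref{Sec2} contains the construction of the ansatz and the main theorem. In Section \ref{Sec3} we establish the properties of the profiles and of the ansatz, and we reduce the theorem to a linear a priori estimate. That estimate is proved in Section \ref{Sec4}.

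\section{Ansatz and main result}\label{Sec2}

\subsection{Notations}
Let $\T=\p_t+v\cdot\nabla_x$ and $\jv=(1+|v|^2)^{1/2}$. The constants $c,C$ and those in $O(\cdot)$ are absolute. The constants $c_U,C_U$ and those in $O_U(\cdot)$ may depend on the Euler flow, but never on $\e$. We write $\Qg$ for the gain part of $Q$, and
\[
L_g=2Q(g,\cdot)=-\nu_g+K_g,\qquad \nu_g(v)=2\pi\int|v-v_*|g(v_*)\,dv_* .
\]
The transpose of $L_g$ with respect to $dv$ is $L_g^*$. For every $g$ it annihilates the collision invariants, that is, the span of $1,v,|v|^2$.

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. For constants $\rho,u,\theta$ and a rotation $\mathsf O$, the substitution
\begin{equation}\label{units}
\tilde t=\rho\sqrt\theta\,t,\qquad \tilde x=\rho\,\mathsf O(x-ut),\qquad \tilde v=\mathsf O(v-u)/\sqrt\theta,\qquad \tilde f=\theta^{3/2}f/\rho
\end{equation}
preserves \eqref{be}, including the value of $\e$, and maps $M[U]$ to $\mu$.

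The spaces $\V_\alpha$ and $\V'_\alpha$ have the norms $\|\jv^{1/2}\mu^{-\alpha}h\|_{L^2_v}$ and $\|\jv^{-1/2}\mu^{-\alpha}h\|_{L^2_v}$. Consider smooth functions $g(z,v)$, $z\in\R$, which may also depend smoothly on parameters. We write $g\in\Gc$ if, for every $\alpha<3/4$, each derivative of $g$ is bounded by a multiple of $\mu^\alpha$, uniformly in $z$ and locally uniformly in the parameters. We write $g\in\Sc$ if $z^kg\in\Gc$ for all $k$.

The slow acoustic speed and mode of $\mu$ in the direction $x_1$ are
\[
s_0=-\sqrt{5/3},\qquad \chi=v_1-|v|^2/\sqrt{15}.
\]
On collision invariants $\psi$, the form $\int(v_1-s_0)\psi^2\mu\,dv$ is nonnegative and vanishes only on $\R\chi$. Let $\mathbf P$ be the projection of $L^2(\mu\,dv)$ onto the collision invariants. Computing Gaussian moments gives, for $\xi=(\xi_0,\xi')\in\R^4$,
\begin{equation}\label{chi}
\mathbf P\big((\xi_0+\xi'\cdot v)\chi\big)=(\xi_0+s_0\xi_1)\chi+s_0(\xi_2v_2+\xi_3v_3),\qquad \int(v_1-s_0)\chi^3\mu\,dv=\frac83 .
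\end{equation}
If $M$ is a Maxwellian, so is $Me^{r\chi}$ for small $r$. Differentiating $Q(Me^{r\chi},Me^{r\chi})=0$ twice gives
\begin{equation}\label{QQ}
2Q(M\chi,M\chi)=-L_M(M\chi^2).
\end{equation}

\subsection{Euler flows with a shock front}\label{flows}
Let $\Sigma_t$, $0\le t\le T$, be a smooth family of closed embedded surfaces in $\Torus^3$, not necessarily connected. Let $n$ be a unit normal field, $\lambda$ the normal speed, and $\Sigma=\bigcup_t\{t\}\times\Sigma_t$. A function is \emph{piecewise smooth} if it is smooth off $\Sigma$ and smooth up to $\Sigma$ from both sides. Its traces carry the subscripts $\pm$, with $n$ pointing to the side $+$, and $[\,\cdot\,]$ is its jump.

An \emph{Euler flow with a shock front} is a piecewise smooth weak solution $U$ of \eqref{euler} on $[0,T]\times\Torus^3$, with $\inf\rho>0$ and $\inf\theta>0$, such that on $\Sigma$
\[
[U]\ne0,\qquad \mathrm{Ma}:=\frac{u_-\cdot n-\lambda}{\sqrt{5\theta_-/3}}>1 .
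\]
These are the Lax shocks. Majda \cite{Ma2} constructed such flows locally in time from compatible data. We measure the strength of the shock by
\[
\delta=\sqrt{5/3}\,(\mathrm{Ma}-1).
\]

Near $\Sigma$ we use coordinates $(y,d)$, $|d|<3d_0$. Here $y\in\Sigma$ is the nearest point of the front at the same time, and $d$ is the signed distance multiplied by $\rho_-(y)$. Thus $\T d=\rho_-(v\cdot n-\lambda)$ on $\Sigma$. Functions of $y$ are extended independently of $d$. Put $A_j=\mathcal F_j'$.

\begin{Lem}[Majda \cite{Ma1}; see also \cite{Me} and {\cite[Chapters 12 and 15]{BS}}]\label{majda}
Let $H$ be piecewise smooth and let $b,G$ be smooth on $\Sigma$, all with values in $\R^5$. There are a piecewise smooth $V$ and a smooth scalar function $\sigma(y)$ such that
\begin{equation}\label{linRH}
\begin{aligned}
&\p_tV+\sum_j\p_j\big(A_j(U)V\big)=H&&\text{off }\Sigma,\\
&\Big[\Big(\p_td+\sum_j\p_jd\,A_j(U)\Big)V\Big]+\p_t\sigma\,[U]+\sum_j\p_j\sigma\,[\mathcal F_j(U)]+\sigma b=G&&\text{on }\Sigma .
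\end{aligned}
\end{equation}
\end{Lem}

This is the linearized shock problem. The cited results state that all Lax shocks of an ideal polytropic gas are uniformly stable, and that a uniformly stable problem has a smooth solution for smooth sources that vanish in the past. They apply to closed fronts by finite speed of propagation. Lemma \ref{majda} prescribes no initial data. To obtain it, extend $\Sigma$ and $U$ smoothly to slightly negative times, keeping the Rankine--Hugoniot relations, and extend $H,G$ so that they vanish near the new initial time.

\subsection{1-D shock profiles}
Take the upstream Maxwellian $\mu$, the normal $e_1$ and the speed $s=s_0-\delta$. Let $M_\delta$ be the downstream Maxwellian. The Rankine--Hugoniot relations show that $e:=(M_\delta-\mu)/\delta$ is smooth in $\delta$, and that
\begin{equation}\label{RH}
\Pi\big((v_1-s)e\big)=0,\qquad e=-\tfrac32\mu\chi+O(\delta)\quad\text{in }\V_{3/4}.
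\end{equation}

\begin{Lem}\label{sw}
For small $\delta>0$ the equation $(v_1-s)\p_zS=Q(S,S)$ has a solution $S_\delta(z,v)$ with limits $\mu$ at $-\infty$ and $M_\delta$ at $+\infty$. It is invariant under rotations about the $v_1$-axis and has the following properties, where $\delta$ is counted among the parameters.
\begin{enumerate}
\item[(i)] $S_\delta\in\Gc$ and $\p_zS_\delta\in\Sc$. Moreover $\sup_{z,v}\mu^{-1/2}|S_\delta-\mu|\to0$ as $\delta\to0$.
\item[(ii)] There is a Schwartz function $\omega_\delta(z)$, smooth in $\delta$, with $0<\omega_\delta\le C\delta^2e^{-c\delta|z|}$ and $|\omega_\delta'|\le C\delta\omega_\delta$, such that in $\V_{3/4}$
\[
S_\delta-\mu=O(\delta),\qquad S_\delta-M[\Pi S_\delta]=O(\omega_\delta),\qquad \p_zS_\delta=-\omega_\delta\big(\mu\chi+O(\delta)\big).
\]
\item[(iii)] If $g\in\Sc$ and $\int_\R\Pi g\,dz=0$, then $(v_1-s)\p_zh-L_{S_\delta}h=g$ has a solution $h\in\Sc$.
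\end{enumerate}
\end{Lem}

The existence of the profile and bounds like (ii) are known \cite{CN,MZ,LY2}. We also need the smooth dependence on all variables and (iii), so we give a proof in Section \ref{pfsw}.

For $y\in\Sigma$ let $S(y,z,v)$ be $S_{\delta(y)}$ written in the original velocity units. That is, we undo \eqref{units} with the state $U_-(y)$ and $\mathsf On=e_1$. Then $(\T d)|_\Sigma\,\p_zS=Q(S,S)$, and $S$ joins $M[U_-]$ to $M[U_+]$. For functions of $(y,z,v)$ the classes $\Gc$ and $\Sc$ are understood in the same way. By a partition of unity in $y$, part (iii) holds globally on $\Sigma$.

\subsection{Construction of the ansatz}\label{ansatz}
Off $\Sigma$ we use a Hilbert expansion $\sum\e^kf_k$ with $f_0=M[U]$:
\begin{equation}\label{outer}
L_{f_0}f_k=\T f_{k-1}-\sum_{0<j<k}Q(f_j,f_{k-j}),\qquad \Pi\,\T f_k=0 .
\end{equation}
Write $f_k=M'[U]U_k+g_k$ with $\Pi g_k=0$. The first equation determines $g_k$. The second is then the first equation of \eqref{linRH} for $V=U_k$, with a known source. All derivatives of $f_k$ are bounded by multiples of $M[U]^\alpha$ for every $\alpha<1$; see the end of Section \ref{pfsw}. In particular, for small $\delta$ their traces on both sides belong to $\Gc$.

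Near $\Sigma$ write $\T=\mathsf b\,\p_d+\T'$, where $\mathsf b=\T d$ and $\T'$ differentiates in $y$. Put $d=\e z$ and expand the coefficients in $\e$. This gives $\e\T\sim\sum\e^j\T_j$, where
\[
\T_0=\mathsf b\,\p_z,\qquad \T_1=(\p_d\mathsf b)\,z\p_z+\T',
\]
and the coefficients are evaluated at $d=0$. The terms of an inner expansion $\sum\e^kF_k(y,z,v)$ must solve $\T_0F_0=Q(F_0,F_0)$ and
\begin{equation}\label{inner}
(\T_0-L_{F_0})F_k=G_k:=-\sum_{j=1}^k\T_jF_{k-j}+\sum_{0<j<k}Q(F_j,F_{k-j}),\qquad k\ge1.
\end{equation}
The polynomials $P_{k,\pm}=\sum_{j\le k}\frac{z^j}{j!}(\p_d^jf_{k-j})_\pm$ solve these equations, since they come from Taylor expansion of \eqref{outer}. Join them with a fixed partition of unity in $z$ to a function $P_k$ that equals $P_{k,\pm}$ for $\pm z\ge1$. The matching condition is
\begin{equation}\label{match}
F_k-P_k\in\Sc .
\end{equation}

We solve \eqref{outer}--\eqref{match} by induction, starting from $F_0=S$. Suppose they hold up to order $k-1$. They continue to hold if we add to $F_{k-1}$ the function
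\[
h_\sigma=S(y,z+\sigma(y),v)-S(y,z,v)\quad(k=1),\qquad h_\sigma=\sigma(y)\,\p_zF_0\quad(k\ge2).
\]
In both cases $h_\sigma\in\Sc$ and $\int h_\sigma\,dz=\sigma[f_0]$. An integration by parts gives
\[
\int_\R\T_1h_\sigma\,dz=(\T'-\p_d\mathsf b)\big(\sigma[f_0]\big).
\]
For any choice of $\sigma$ and $U_k$, the function $g=G_k-(\T_0-L_{F_0})P_k$ belongs to $\Sc$, because the $P_{j,\pm}$ solve \eqref{inner}. Since $\Pi Q=0$,
\[
\int_\R\Pi g\,dz=G-\big[\Pi\big(\mathsf b\,M'[U]U_k\big)\big]-\Pi\big((\T'-\p_d\mathsf b)(\sigma[f_0])\big),
\]
where $G$ is smooth and does not depend on $(\sigma,U_k)$. Now $\Pi((\T'\sigma)[f_0])=\p_t\sigma[U]+\sum\p_j\sigma[\mathcal F_j(U)]$. Hence the condition $\int\Pi g\,dz=0$ has the form of the second equation of \eqref{linRH}. We choose $(U_k,\sigma)$ by Lemma \ref{majda}. Then Lemma \ref{sw}(iii) provides $F_k-P_k\in\Sc$, and the induction is complete.

From now on $\sigma$ denotes the shift found at the first step, so that $F_0=S(y,z+\sigma(y),v)$. Fix a smooth function $0\le\vartheta\le1$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. The ansatz is
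\begin{equation}\label{F}
F^\e=\vartheta\Big(\frac d{\sqrt\e}\Big)\sum_{k=0}^{17}\e^kF_k\Big(y,\frac d\e,v\Big)+\Big(1-\vartheta\Big(\frac d{\sqrt\e}\Big)\Big)\sum_{k=0}^{17}\e^kf_k .
\end{equation}

\subsection{Main theorem}
Set
\[
m(v)=\exp\Big(-\frac{|v|^2}{10\sup\theta}\Big),\qquad \|f\|=\operatorname*{ess\,sup}_{x,v}\frac{|f(x,v)|}{m(v)} .
\]
Solutions are understood in the mild sense, that is, integrated along the lines $x+tv$.

\begin{Thm}\label{mt}
There is an absolute constant $\mathrm{Ma}_*>1$ with the following property. Let $T>0$, and let $U$ be an Euler flow with a shock front on $[0,T]\times\Torus^3$ such that $\mathrm{Ma}\le\mathrm{Ma}_*$ on $\Sigma$. Then for $0<\e\le\e_0(U)$ the following statements hold.
\begin{enumerate}
\item[(i)] The function $f_{\rm in}=\max(F^\e(0),0)$ satisfies
\begin{equation}\label{data}
f_{\rm in}\ge0,\qquad \|f_{\rm in}-F^\e(0)\|\le\e^8 .
\end{equation}
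\item[(ii)] For every $f_{\rm in}$ satisfying \eqref{data}, the problem \eqref{be} has a unique nonnegative solution $f^\e$ on $[0,T]$ with $\sup_t\|f^\e(t)\|<\infty$. It satisfies $\sup_t\|f^\e(t)-F^\e(t)\|\le C_U\e^5$.
\item[(iii)] For $0\le t\le T$, with $\pm$ denoting the sign of $d$,
\begin{equation}\label{layer}
\Big\|f^\e-M[U]-\vartheta\Big(\frac d{d_0}\Big)\Big\{S\Big(y,\frac d\e+\sigma(y),v\Big)-M[U_\pm(y)]\Big\}\Big\|\le C_U\e .
\end{equation}
In particular, for $1\le p<\infty$,
\begin{equation}\label{rate}
c_U\e^{1/p}\le\big\|f^\e(t)-M[U(t)]\big\|_{L^p_xL^1_v}\le C_U\e^{1/p}.
\end{equation}
\end{enumerate}
\end{Thm}

\begin{Rem}
The number $\mathrm{Ma}_*$ does not depend on $T$, on the geometry of the front, or on the range of $(\rho,u,\theta)$. In particular the ratio $\sup\theta/\inf\theta$ is arbitrary. As in \cite{Yu1}, the shocks are weak and do not meet, and the data are prepared. The theorem does not cover strong shocks or the formation of a shock.
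\end{Rem}

\begin{Rem}
Deng, Hani and Ma \cite[Theorem 1]{DHM} derive a solution of the Boltzmann equation on $\Torus^3$ from hard sphere dynamics in the Boltzmann--Grad limit. They require Gaussian upper bounds on the solution and on the spatial gradient of its initial value. For fixed $\e$, the solution with the data in (i) has these bounds. Their theorem and Theorem \ref{mt} thus realize $M[U]$, including its shock fronts, as an iterated limit of one-particle distributions of Newtonian hard spheres.
\end{Rem}

\section{Preliminaries and formulation of problem}\label{Sec3}
We put $\delta_0=\sqrt{5/3}\,(\mathrm{Ma}_*-1)$. This absolute constant will be decreased finitely many times. The Knudsen number is then taken small depending on $U$.

\subsection{Useful estimates}
\begin{Lem}\label{coll}
Let $G$ be a Maxwellian and $0<\alpha<1$. The following estimates hold with constants that are locally uniform in $G$ and $\alpha$.
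\begin{enumerate}
\item[(i)] $\big|\int\phi\,Q(f,g)\,dv\big|\le C\|\jv^{\frac12}G^{\frac12}\phi\|_{L^2}\|\jv^{\frac12}G^{-\frac12}f\|_{L^2}\|\jv^{\frac12}G^{-\frac12}g\|_{L^2}$.
\item[(ii)] $L_G^*$ is symmetric in $L^2(G\,dv)$. If $\phi$ is orthogonal to the collision invariants in this space, then $-\int G\phi L_G^*\phi\,dv\ge c\int\jv G\phi^2\,dv$.
\item[(iii)] If $|g|\le G$, then the operators $G^{-\alpha}K_gG^\alpha$ and $G^{-\alpha}\Qg(g,G^\alpha\,\cdot)$ have kernels bounded by $C|v-v'|^{-1}e^{-c|v-v'|^2}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Parts (i) and (ii) are classical; see \cite[Lemma B.1]{LY1} and \cite[Chapter 3]{Gl}. By Carleman's formula, the kernel of $K_g$ is
\begin{equation}\label{carleman}
\frac{c_1}{|v-v'|}\int_{v+(v-v')^\perp}g\;-\;2\pi|v-v'|\,g(v),
\end{equation}
where $c_1$ is a constant and the first term is the kernel of $2\Qg(g,\cdot)$. We may take $G=\mu$. Let $r=|v-v'|$ and $p=v\cdot(v-v')/r$. After conjugation the first term is at most $Cr^{-1}\exp(-\frac12p^2+\alpha pr-\frac\alpha2r^2)\le Cr^{-1}e^{-\alpha(1-\alpha)r^2/2}$. The second is at most $Cr\mu^{1-\alpha}(v)\mu^\alpha(v')$.
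\end{proof}

\subsection{Proof of Lemma \ref{sw}}\label{pfsw}
Write $L=L_\mu$, $\langle f,g\rangle=\int fg\mu^{-1}dv$ and $B(f,g)=\langle(v_1-s)f,g\rangle$. Let $\mathfrak N$ be the kernel of $L$, and let $\frac12\le\alpha\le\frac34$.

Cut off the kernel \eqref{carleman} of $K_\mu$ near the diagonal and at infinity. This gives an operator $K^0$ with kernel in $C_c^\infty$. By Lemma \ref{coll}(iii) and Schur's test, we can make $K_\mu-K^0:\V_\alpha\to\V'_\alpha$ as small as we wish. Then for all $k\in\R$
\begin{equation}\label{damp}
\operatorname{Re}\int\big(ik(v_1-s)h-Lh+K^0h\big)\bar h\,\mu^{-2\alpha}dv\ge c\|h\|_{\V_\alpha}^2 .
\end{equation}
The operator in \eqref{damp} is therefore invertible from $\V_\alpha$ to $\V'_\alpha$ for each such $\alpha$. Consequently, if $h\in\V_{1/2}$,
\begin{equation}\label{gain}
ik(v_1-s)h-Lh=g\quad\Longrightarrow\quad\|h\|_{\V_\alpha}\le C\big(\|g\|_{\V'_\alpha}+\|h\|_{\V_{1/2}}\big).
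\end{equation}

\smallskip\noindent\emph{Step 1. A problem with constant coefficients.}
By \eqref{chi}, $(v_1-s_0)\mu\chi\perp\mathfrak N$. Let $\gamma\perp\mathfrak N$ solve $L\gamma=(v_1-s_0)\mu\chi$. Then $\gamma\in\V_{3/4}$ and $\langle L\gamma,\gamma\rangle<0$. When $\delta=0$, the null space of $B$ on $\mathfrak N$ is $\R\mu\chi$, and $B(\mu\chi,\gamma)\ne0$. So $B$ is nondegenerate on $\mathcal C=\mathfrak N\oplus\R\gamma$ for all small $\delta$. Let $\W_\delta$ be the $B$-orthogonal complement of $\mathcal C$ in $\V_{1/2}$. Then $\V_{1/2}=\mathcal C\oplus\W_\delta$ with uniformly bounded projections, and hence $-L$ is uniformly coercive on $\W_\delta$.

Given $g(z,v)$ with $\Pi g=0$, we look for a scalar $\kappa(z)$ and $w(z)\in\W_\delta$ such that
\begin{equation}\label{model}
\Lc(\kappa,w):=(v_1-s)(\kappa e+\p_zw)-Lw=g .
\end{equation}
Both sides are orthogonal to $\mathfrak N$, by \eqref{RH}. Pairing with $\gamma$ gives
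\begin{equation}\label{kappa}
\kappa B(e,\gamma)=\langle g,\gamma\rangle+\langle w,L\gamma\rangle,\qquad B(e,\gamma)=-\tfrac32\langle L\gamma,\gamma\rangle+O(\delta).
\end{equation}
Since $B(w,\mu\chi)=0$, both $\langle w,L\gamma\rangle$ and $B(e,w)$ are $O(\delta)\|w\|_{\V_{1/2}}$. Eliminate $\kappa$ by \eqref{kappa}, take the Fourier transform in $z$, and pair with $\W_\delta$. The term $ikB(w,\bar w)$ is imaginary, so the resulting form is coercive uniformly in the frequency $k$. The Lax--Milgram lemma and \eqref{gain} show that \eqref{model} has a unique solution, and that
\[
\Lc^{-1}:L^2_z(\V'_\alpha\cap\ker\Pi)\to L^2_z(\R\times\V_\alpha)
\]
is bounded uniformly in $\delta$.

Call a weight $\varpi(z)>0$ \emph{slow} if $|\varpi'|/\varpi$ is below a small absolute constant. Conjugation by a slow weight is a small perturbation of $\Lc$, so $\Lc$ is invertible with such weights as well. Small exponential weights centred at arbitrary points give invertibility on the uniformly local spaces $H^j_{\rm ul}$. Polynomial weights show that $\Lc^{-1}$ preserves rapid decay.

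\smallskip\noindent\emph{Step 2. The profile.}
We correct the bimodal approximation of Mott-Smith \cite{MS}, and set
\begin{equation}\label{MS}
S=\mu+\delta q\,e+\delta^2q(1-q)w,\qquad q=\Big(1+\exp\Big(-\delta\int_0^z\kappa\Big)\Big)^{-1}.
\end{equation}
Then $q'=\delta\kappa q(1-q)$. Also $Le=-\delta Q(e,e)$, because $Q(M_\delta,M_\delta)=0$. After division by $\delta^2q(1-q)$, the profile equation becomes
\begin{equation}\label{fix}
\Lc(\kappa,w)=-Q(e,e)+\delta\big\{2qQ(e,w)-(1-2q)\kappa(v_1-s)w\big\}+\delta^2q(1-q)Q(w,w).
\end{equation}
The right side lies in $\ker\Pi$. The pair $X_\delta=-\Lc^{-1}Q(e,e)$ is independent of $z$. By \eqref{chi}, \eqref{QQ}, \eqref{RH} and \eqref{kappa}, its first component is $\kappa_0+O(\delta)$, where $\kappa_0=2/|\langle L\gamma,\gamma\rangle|>0$.

On a small fixed ball around $X_\delta$ in $H^1_{\rm ul}(\R\times\V_{3/4})$ we have $\kappa\ge\kappa_0/2$, and so $q(1-q)\le e^{-c\delta|z|}$. Since $\delta|z|e^{-c\delta|z|}\le C$, the map $\kappa\mapsto q$ is Lipschitz there in $H^1_{\rm ul}$, uniformly in $\delta$. By Lemma \ref{coll}(i), equation \eqref{fix} is a fixed point problem for a contraction with constant $O(\delta)$. Its solution is $X_\delta+O(\delta)$. It has the stated symmetry by uniqueness.

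\smallskip\noindent\emph{Step 3. Regularity in $z$ and $\delta$.}
Take successive difference quotients of \eqref{fix} in $z$. The function $q$ has one more derivative than $\kappa$. The highest derivative of $(\kappa,w)$ appears on the right with a coefficient bounded by $C\delta$, where $C$ does not depend on the order. Hence $\|(\kappa,w)-X_\delta\|_{H^j_{\rm ul}}\le C_j\delta$ for every $j$. The same argument shows that the linearization of \eqref{fix} is invertible on every $H^j_{\rm ul}$, $j\ge1$.

Identify $\W_\delta$ with $\W_0$ by projecting along $\mathcal C$. By the resolvent identity, each $\delta$-derivative of $\Lc^{-1}$ costs one $z$-derivative. The map $(\delta,\kappa)\mapsto q$ is smooth for $\delta>0$, because $q(1-q)$ decays exponentially. Difference quotients in $\delta$ and induction now show that $(\kappa,w)$ is smooth in $\delta>0$ with values in every $H^j_{\rm ul}$.

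Part (ii) follows from \eqref{MS} with $\omega_\delta=\frac32\kappa_0\delta^2q(1-q)$. For its second estimate, note that $(1-q)\mu+qM_\delta$ is the linear interpolant of $U\mapsto M[U]$ on a segment of length $O(\delta)$. The interpolation error is $O(\delta^2q(1-q))$.

\smallskip\noindent\emph{Step 4. The linearized equation.}
For small $\delta>0$ the map $h\mapsto\Pi((v_1-s)h)$ is invertible on $\mathfrak N$. So there is an $\mathfrak N$-valued $h_1\in\Sc$ with $\Pi((v_1-s)h_1)=\int_{-\infty}^z\Pi g$. Subtracting it, we may assume that $\Pi g=0$. We seek
\[
h=\zeta(z)\,\p_zS+\tilde w,\qquad \tilde w(z)\in\W_\delta .
\]
The function $\p_zS=\delta q'(e+O(\delta))$ solves the homogeneous equation. With $\tilde\kappa=\delta q'\zeta'$, the equation for $h$ therefore reads $\Lc(\tilde\kappa,\tilde w)=g+O(\delta)(\tilde\kappa,\tilde w)$. The last term lies in $\ker\Pi$, since $(v_1-s)\p_zS=Q(S,S)$. By Steps 1 and 3 there is a solution that is smooth in $z$ and in the parameters. All its derivatives decay rapidly in $\R\times\V_\alpha$, for each $\alpha<\frac34$.

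Take $\zeta(0)=0$. Then $\tilde\zeta=q(1-q)\zeta$ solves
\[
\tilde\zeta'=\delta\kappa(1-2q)\tilde\zeta+\tilde\kappa/(\delta^2\kappa).
\]
The coefficient of $\tilde\zeta$ is at most $-c\delta$ near $+\infty$ and at least $c\delta$ near $-\infty$. Hence $\tilde\zeta$ and its derivatives decay rapidly, and so does $\zeta\,\p_zS$.

\smallskip\noindent\emph{Step 5. Regularity in $v$.}
Let $\tau$ be a small translation in $v$ and $D$ its difference quotient. Since $Q$ commutes with translations,
\[
(v_1-s)\p_zDS-Q(S+\tau S,DS)+K^0DS=K^0DS-(Dv_1)\,\tau\p_zS .
\]
For $\alpha<\frac34$ and small translations, $S+\tau S=2\mu+O(\delta)$ in $\V_\alpha$. By \eqref{damp}, the operator on the left is then coercive, also with slow weights. The right side is bounded independently of the translation, because $K^0$ has a smooth kernel. This bounds $\nabla_vS$.

Further differentiation leaves the same operator on the highest term. The other terms have fewer $v$-derivatives, or the same number of $v$-derivatives and fewer of the remaining ones. Induction and Sobolev embedding give $S\in\Gc$. The same argument with polynomial weights gives $\p_zS\in\Sc$ and $h\in\Sc$. The bounds for the $(z,v)$-derivatives of $S$ are uniform in $\delta$. Interpolating them with $S-\mu=O(\delta)$ proves the last statement of (i). \qed

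\smallskip
For any $\alpha<1$ we can choose $K^0$, depending on $\alpha$, so that \eqref{damp} and \eqref{gain} hold. Then Step 5 without the variable $z$ shows that $L^{-1}$ preserves the class of functions in $\ker\Pi$ whose derivatives are bounded by multiples of $\mu^\alpha$ for all $\alpha<1$. This gives the bounds on $f_k$ used in Section \ref{ansatz}.

\subsection{Properties of the ansatz}
Write $F=F^\e$ and $M=M[\Pi F]$. Let $(\bar\rho,\bar u,\bar\theta)$ be smooth fields, independent of $\e$, that equal $(\rho_-,u_-,\theta_-)(y)$ near $\Sigma$. We obtain them by interpolating between these values and $(\rho,u,\theta)$ in a thin neighbourhood of $\Sigma$. Let $\bar M$ be the associated Maxwellian. The choice of $m$ gives $\bar M^{1/4}\le C_Um$. Put
\[
Z_0=\bar\theta^{-1/2}(\p_t+\bar u\cdot\nabla_x),\qquad Z_j=\p_j\quad(j=1,2,3).
\]
With an absolute constant $\Lambda\ge1$ to be fixed in Section \ref{Sec4}, define
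\[
\omega=\vartheta\Big(\frac d{\sqrt\e}\Big)\,\omega_{\delta(y)}\Big(\frac d\e+\sigma\Big),\qquad a=1+\Lambda\,\vartheta\Big(\frac d{d_0}\Big)\int_0^{d/\e+\sigma}\omega_{\delta(y)}(z)\,dz .
\]

By \emph{local units} at a point $(t,x)$ we mean the substitution \eqref{units} with the values of $(\bar\rho,\bar u,\bar\theta)$ at that point, and with $\mathsf On=e_1$ if the point is near $\Sigma$. It multiplies $Z=(Z_0,\dots,Z_3)$ by a constant and a rotation. In local units, at the chosen point, $\bar M=\mu$ and $Z=(\p_t,\nabla_x)$. If the neighbourhood above is thin enough, then $U$ differs there from $\Pi\mu$ by $O(\delta_0)$. Let $N=(-s_0,1,0,0)$.

\begin{Lem}\label{prop}
The residual $\mathcal R=\T F-\e^{-1}Q(F,F)$ and the ansatz satisfy
\begin{equation}\label{res}
\e^{-8}|\mathcal R|+|F|+|\nabla_vF|+\e|\nabla_{t,x}F|\le C_U\bar M^{7/10}.
\end{equation}
In local units at any point we have $|F-\mu|\le\eta_0\mu^{1/2}$, where $\eta_0\to0$ as $\delta_0\to0$. Moreover, in $\V_{2/3}$,
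\begin{gather}
F-\mu=O(\delta_0),\qquad F-M=O(\omega)+O_U(\sqrt\e),\label{S1}\\
\e Z_iF=-\omega\big(N_i\mu\chi+O(\delta_0)\big)+O_U(\e).\label{S2}
\end{gather}
Finally, $\omega\le C\delta_0^2$, $|a-1|\le C\Lambda\delta_0$, and
\begin{equation}\label{S3}
\e|Z\omega|\le C\delta_0\omega+C_U\e,\qquad \e Z_ia=\Lambda\omega\big(N_i+O(\delta_0)\big)+O_U(\e).
\end{equation}
\end{Lem}

\begin{proof}
The pointwise bounds that follow all carry the factor $\bar M^{7/10}$, which we omit. By \eqref{match}, $F_k$ and its $(y,v)$-derivatives are $O_U(\langle z\rangle^k)$, and $\p_zF_k=O_U(\langle z\rangle^{k-1})$. On $|d|\le2\sqrt\e$ we have $\e\langle z\rangle\le3\sqrt\e$. By \eqref{inner} and Taylor's formula, the inner sum in \eqref{F} solves $\e\T f=Q(f,f)$ there with an error $O_U((\e\langle z\rangle)^{18})=O_U(\e^9)$. The outer sum solves it with an error $O_U(\e^{18})$. On each side of $\Sigma$, for $|d|\le2\sqrt\e$,
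\begin{equation}\label{diff}
\sum_{k\le17}\e^kF_k-\sum_{k\le17}\e^kf_k=\sum_{k\le17}\e^k(F_k-P_{k,\pm})+O_U(\e^9).
\end{equation}
This is $O_U(\e^9)$ where $|d|\ge\sqrt\e$, and \eqref{res} follows.

On $|d|\le2\sqrt\e$ the same bounds give $F=F_0+O_U(\sqrt\e)$ and $\e Z_iF=(Z_id)\,\p_zF_0+O_U(\e)$. In local units, $Z_id=N_i+O(\delta_0)$ there. Outside the set $|d|\le\sqrt\e$ we have $F=M[U]+O_U(\e)$ and $ZF=O_U(1)$, and $\omega_\delta(d/\e+\sigma)$ is smaller than any power of $\e$. The remaining statements now follow from Lemma \ref{sw}(i) and (ii).
\end{proof}

In particular $\nu_F\ge c\jv$ in local units. The ansatz may be negative at large velocities. The next lemma shows that its negative part $F^-=\max(-F,0)$ is negligible.

\begin{Lem}\label{pos}
We have $\|F^-(0)\|\le C_U\e^9$.
\end{Lem}

\begin{proof}
Extend $\Sigma$, $\bar M$, $f_k$ and $F_k-P_k$ smoothly to slightly negative times, within their classes. The equations of Section \ref{ansatz} hold to infinite order at $t=0$. Hence \eqref{res} and the bound $|F-\mu|\le2\eta_0\mu^{1/2}$ remain valid for $t\ge-\sqrt\e$. In local units $F$ is therefore positive for $|v|\le r_0$, where $r_0\to\infty$ as $\delta_0\to0$.

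Let $h=F^-/\bar M^{1/4}$ and $H(t)=\max_{x,v}h$. For $|v|\ge\e^{-1/4}$ we have $h\le\e^9$ by \eqref{res}. At points where $F<0$,
\[
\e\T F^-+\nu_FF^-\le2\Qg(|F|,F^-)+\e|\mathcal R| .
\]
At such a point, in local units, $\nu_F\ge cr_0$. By Lemma \ref{coll}(iii) with $G=\mu^{1/2}$ and $\alpha=\frac12$, the gain term is at most $CH\bar M^{1/4}$. Also $\e|\T\log\bar M|\le C_U\e^{1/4}$ for $|v|\le\e^{-1/4}$. Choose $\delta_0$ so small that $cr_0\ge C+2$. At a positive maximum of $h$ we have $\nabla_xh=0$. It follows that
\[
\e H'\le-c_UH+C_U\e^9
\]
at almost every time at which $H>\e^9$. Since $H(-\sqrt\e)\le C_U$, we obtain $H(0)\le C_U\e^9$.
\end{proof}

\subsection{Formulation of problem and the a priori estimate}
The perturbation $\tilde f=f-F$ must solve
\begin{equation}\label{pert}
\T\tilde f=\e^{-1}L_F\tilde f+\e^{-1}Q(\tilde f,\tilde f)-\mathcal R .
\end{equation}
We first consider the linear equation
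\begin{equation}\label{lin}
\T g=\e^{-1}L_Fg+R .
\end{equation}
Since $|F|\le C_Um^2$, Lemma \ref{coll}(iii) shows that $K_F$ is bounded for the norm $\|\cdot\|$. Also $\nu_F\ge c_U\jv$. For fixed $\e$, Duhamel iteration therefore gives a unique solution of \eqref{lin} with $\sup_t\|g\|<\infty$, provided the right side of \eqref{ape-est} is finite.

\begin{Prop}\label{ape}
Under the assumptions of Theorem \ref{mt}, the solution of \eqref{lin} satisfies
\begin{equation}\label{ape-est}
\sup_{0\le t\le T}\|g(t)\|\le C_U\e^{-3}\Big(\|g(0)\|+\sup_{0\le t\le T}\|\jv^{-1}R(t)\|\Big).
\end{equation}
\end{Prop}

\subsection{Proof of Theorem \ref{mt}}
Part (i) follows from Lemma \ref{pos}.

Since $m'm_*'=mm_*$, we have $\|\jv^{-1}Q(f,g)\|\le C_U\|f\|\|g\|$. Given $\tilde f$, solve \eqref{lin} with $R=\e^{-1}Q(\tilde f,\tilde f)-\mathcal R$ and $g(0)=f_{\rm in}-F(0)$. By \eqref{data}, \eqref{res} and Proposition \ref{ape},
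\[
\sup_t\|g\|\le C_U\e^5+C_U\e^{-4}\sup_t\|\tilde f\|^2 .
\]
On the ball of radius $2C_U\e^5$, the map $\tilde f\mapsto g$ is thus a contraction with constant $O_U(\e)$. Its fixed point solves \eqref{pert}, and $f^\e=F+\tilde f$ satisfies the estimate in (ii).

For this solution $\nu_{f^\e}\ge0$, so $\e\T(f^\e)^-\le2\Qg(|f^\e|,(f^\e)^-)$. Lemma \ref{coll}(iii) and Gr\"onwall's inequality for $\sup_{x,v} m^{-1/2}(f^\e)^-$ give $f^\e\ge0$. The difference of two nonnegative solutions $f_1,f_2$ solves $\e\T g=L_{(f_1+f_2)/2}\,g$. The same argument shows that it vanishes.

Estimate \eqref{layer} follows from (ii) and \eqref{diff}. The term in braces in \eqref{layer} decays rapidly in $d/\e$, which gives the upper bound in \eqref{rate}. At $d=0$ this term jumps by $-[f_0]$, whose $L^1_v$ norm is bounded below on $\Sigma$. So for each $y$ it has $L^1_v$ norm at least $c_U$ on an interval of $d$ of length $c_U\e$. This gives the lower bound. \qed

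\section{The a priori estimate}\label{Sec4}

\subsection{The adjoint problem}
Fix $t_1\le T$ and a smooth function $\phi_1(x,v)$ supported in $|v|\le r$. Consider the backward problem
\begin{equation}\label{adj}
-\T\phi=\e^{-1}L_F^*\phi\quad(0\le t\le t_1),\qquad \phi(t_1)=\phi_1 .
\end{equation}
By Lemma \ref{coll}(iii) with $G=m^2$ and $\alpha=\frac14$, the operator $K_F^*$ and its $(t,x)$-derivatives are bounded on $L^2(\jv^km\,dv)$ for every $k$. For fixed $\e$, the solution of \eqref{adj} therefore has all its $(t,x)$-derivatives in $L^2(\jv^km\,dvdx)$. This justifies the computations below.

\begin{Lem}\label{adjest}
The solution of \eqref{adj} satisfies
\[
\sup_{0\le t\le t_1}\|m^{1/2}\phi(t)\|_{L^2_{x,v}}\le C_{U,r}\,\e^{-3/2}\big(\|\phi_1\|_{L^2_{x,v}}+\e\|\nabla_x\phi_1\|_{L^2_{x,v}}\big).
\]
\end{Lem}

Let $\Phi=(\Phi_0,\dots,\Phi_3)$ with $\Phi_i=Z_i\phi$. Then
\[
-\T\Phi_i=\e^{-1}L_F^*\Phi_i+\e^{-1}L^*_{Z_iF}\phi+[Z_i,\T]\phi,\qquad |[Z_i,\T]\phi|\le C_U\jv|\Phi| .
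\]
We use the weight
\[
W=aM+\omega^{3/2}m_1+\e m,\qquad m_1=\bar\rho\,\bar\theta^{-3/2}\mu^{1/2}\big((v-\bar u)/\sqrt{\bar\theta}\big).
\]
The first term is the main one. The other two control large velocities, in the spirit of the two-weight method of \cite{LYY}. We have
\begin{equation}\label{energy}
-\frac12\frac d{dt}\iint W|\Phi|^2\,dvdx=\int\mathcal I[W]\,dx,
\end{equation}
where
\[
\mathcal I[W]=\int\Big\{-\frac12(\T W)|\Phi|^2+W\sum_i\Phi_i\Big(\frac1\e L_F^*\Phi_i+\frac1\e L^*_{Z_iF}\phi+[Z_i,\T]\phi\Big)\Big\}\,dv .
\]

\begin{Lem}\label{key}
There are absolute constants $\Lambda$ and $\delta_0$ such that $\frac12\le a\le2$ and, at every point $(t,x)$,
\[
\mathcal I[W]\le C_U\int M|\Phi|^2\,dv .
\]
\end{Lem}

\begin{proof}[Proof of Lemma \ref{adjest}]
We have $\e m\le W\le C_Um$. By \eqref{energy}, Lemma \ref{key} and Gr\"onwall's inequality,
\[
\|m^{1/2}\Phi(t)\|_{L^2}\le C_U\e^{-1/2}\|m^{1/2}\Phi(t_1)\|_{L^2}.
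\]
By \eqref{adj}, the last norm is at most $C_{U,r}(\|\nabla_x\phi_1\|_{L^2}+\e^{-1}\|\phi_1\|_{L^2})$. Since $|\p_t\phi|\le C_U|\Phi|$, an integration in time completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{key}}
Fix a point and pass to local units. This multiplies $\mathcal I[W]$ by a positive constant. At the point we now have $m_1=\mu^{1/2}$ and
\[
\T\phi=\Phi_0+\sum_{j=1}^3v_j\Phi_j .
\]
The weight $m$ becomes another Gaussian, which is still independent of $(t,x)$. Put $m_0=M$, $m_2=m$, and
\[
|\psi|_j^2=\int\jv m_j|\psi|^2\,dv\quad(j=0,1,2),\qquad \mathcal H=\int\jv^3m_1|\Phi|^2\,dv .
\]
Separating large and small velocities, we see that for every $\eta>0$
\begin{equation}\label{split}
\int(\jv^3m_1+m)|\psi|^2\,dv\le\eta|\psi|_2^2+C_{U,\eta}\int M|\psi|^2\,dv .
\end{equation}

Let $\psi^\perp$ be the part of $\psi$ orthogonal to the collision invariants in $L^2(M\,dv)$. We also separate the acoustic mode:
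\[
\Phi=\xi\chi+\Phi^\flat,\qquad \xi\in\R^4,\qquad \int M\chi\,\Phi^\flat\,dv=0 .
\]
Then $|\Phi|_0$ is comparable to $|\xi|+|\Phi^\flat|_0$.

\subsubsection{Bounds for the collision terms}
Lemma \ref{coll}(i) gives
\begin{equation}\label{bil}
\Big|\int m_j\psi\,L_g^*\tilde\psi\,dv\Big|\le C\|g\|_{\V_{2/3}}|\psi|_j|\tilde\psi|_j,\qquad j=0,1 .
\end{equation}
For $j=2$ we treat $\nu_g$ and $K_g^*$ separately, so that the leading constant stays absolute. If $g=F$ or $g=\e Z_iF$, then \eqref{res} and Lemma \ref{coll}(iii) give
\begin{equation}\label{bil2}
|\nu_g|\le C\|g\|_{\V_{2/3}}\jv,\qquad \|K_g^*\|_{L^2(m\,dv)\to L^2(m\,dv)}\le C_U .
\end{equation}
Since $|F|\le C\mu^{1/2}$, the operator $K_F^*$ is bounded on $L^2(m_1dv)$ by an absolute constant. Using $\nu_F\ge c\jv$ and separating large and small velocities again, we obtain
\begin{equation}\label{coer}
\int m_1\psi L_F^*\psi\,dv\le-c|\psi|_1^2+C|\psi|_0^2,\qquad \int m\psi L_F^*\psi\,dv\le-c|\psi|_2^2+C_U|\psi|_0^2 .
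\end{equation}

\subsubsection{The equation as a constraint}
Since $L_F^*$ annihilates the collision invariants, \eqref{adj} reads
\begin{equation}\label{constraint}
L_F^*\phi^\perp=-\e\,\T\phi .
\end{equation}
Multiply by $m_j\phi^\perp$ and integrate in $v$. For $j=0$ use Lemma \ref{coll}(ii), \eqref{bil} and $F-M=O(\delta_0)$. For $j=1,2$ use \eqref{coer}. This gives
\begin{equation}\label{micro}
|\phi^\perp|_0\le C\e|\Phi|_0,\qquad|\phi^\perp|_1\le C\e|\Phi|_1,\qquad|\phi^\perp|_2\le\e\big(C|\Phi|_2+C_U|\Phi|_0\big).
\end{equation}

Next multiply \eqref{constraint} by $M\psi$, where $\psi$ is one of $1,v_j,|v|^2$. Since $L_M(M\psi)=0$,
\[
\int M\psi\,\T\phi\,dv=-\e^{-1}\int M\psi\,L^*_{F-M}\phi^\perp\,dv=O(\delta_0|\Phi|_0).
\]
Hence $\mathbf P((\xi_0+\xi'\cdot v)\chi)=O(|\Phi^\flat|_0+\delta_0|\Phi|_0)$. By \eqref{chi}, the left side controls $\xi_0+s_0\xi_1$, $\xi_2$ and $\xi_3$. Therefore
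\begin{equation}\label{normal}
\xi=\xi_1N+O\big(|\Phi^\flat|_0+\delta_0|\Phi|_0\big).
\end{equation}
In words, the gradient of the acoustic mode is normal to the front, up to terms that we can control.

\subsubsection{The two auxiliary weights}
Write $\e^{-1}L^*_{Z_iF}\phi=\e^{-1}L^*_{\e Z_iF}(\phi^\perp/\e)$. By \eqref{S2}, $\e Z_iF=O(\delta_0)$ in $\V_{2/3}$. Since $\T m=0$, estimates \eqref{split} and \eqref{bil2}--\eqref{micro} give
\begin{equation}\label{I2}
\mathcal I[\e m]\le-c|\Phi|_2^2+C_U\mathcal H .
\end{equation}
By \eqref{S3}, $\e|\T(\omega^{3/2}m_1)|\le C\delta_0\jv\omega^{3/2}m_1+C_U\e\jv^3m_1$. Thus \eqref{bil}, \eqref{coer} and \eqref{micro} give
\begin{equation}\label{I1}
\e\,\mathcal I[\omega^{3/2}m_1]\le\omega^{3/2}\big(-c|\Phi|_1^2+C|\Phi|_0^2\big)+C_U\e\mathcal H .
\end{equation}

\subsubsection{The main weight}
We require $\Lambda\delta_0$ to be so small that $\frac12\le a\le2$. The commutator contributes at most $C_U\e\mathcal H$ to $\e\,\mathcal I[aM]$. Four terms remain.

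\smallskip\noindent\emph{Collisions.} Write $L_F^*=L_M^*+L^*_{F-M}$. Lemma \ref{coll}(ii), \eqref{S1} and \eqref{bil} give
\begin{equation}\label{Ta}
\begin{aligned}
a\int M\Phi\cdot L_F^*\Phi\,dv&\le-c|\Phi^\perp|_0^2+(C\omega+C_U\sqrt\e)|\Phi^\perp|_0|\Phi|_0\\
&\le-\tfrac c2|\Phi^\perp|_0^2+C\omega^2|\Phi|_0^2+C_U\e\mathcal H .
\end{aligned}
\end{equation}

\smallskip\noindent\emph{The derivative of $a$.} By \eqref{S3}, $\e\T a=\Lambda\omega(v_1-s_0+O(\delta_0\jv))+O_U(\e\jv)$. The form $\int(v_1-s_0)\psi^2\mu\,dv$ on the collision invariants is nonnegative with null space $\R\chi$. Hence
\begin{equation}\label{Tb}
-\frac\e2\int(\T a)M|\Phi|^2dv\le\Lambda\omega\big(-c|\Phi^\flat|_0^2+C\delta_0|\Phi|_0^2+C|\Phi^\perp|_0|\Phi|_0\big)+C_U\e\mathcal H .
\end{equation}

\smallskip\noindent\emph{The derivative of $M$.} Taking moments in \eqref{S2}, we find
\[
\e\T M=-\omega M\big((v_1-s_0)\chi+O(\delta_0\jv^3)\big)+O_U(\e\jv^3M).
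\]
By the Cauchy--Schwarz inequality, $\int\jv^3M|\Phi^\perp|^2dv\le C|\Phi^\perp|_0|\Phi|_1$. The second identity in \eqref{chi} now gives
\begin{equation}\label{Tc}
-\frac\e2a\int(\T M)|\Phi|^2dv\le\frac43a\omega|\xi|^2+C\omega\big(\mathcal E+|\Phi^\perp|_0|\Phi|_1\big)+C_U\e\mathcal H,
\end{equation}
where $\mathcal E=|\Phi^\flat|_0|\Phi|_0+\delta_0|\Phi|_0^2$.

\smallskip\noindent\emph{The derivative of the collision operator.} This term compensates the first term on the right of \eqref{Tc}. It equals
\[
J=a\sum_i\int M\Phi_i\,L^*_{Z_iF}\phi\,dv=a\sum_i\int\frac{\phi^\perp}\e\,2Q(\e Z_iF,M\Phi_i)\,dv .
\]
Replace $\e Z_iF$ by $-\omega N_iM\chi$ and $\Phi_i$ by $\xi_i\chi$. By \eqref{S2}, \eqref{bil} and \eqref{micro},
\[
J\le-a\omega(N\cdot\xi)\int\frac{\phi^\perp}\e\,2Q(M\chi,M\chi)\,dv+C\omega\mathcal E+C_U\e\mathcal H .
\]
We evaluate the integral using \eqref{QQ}, then \eqref{constraint} and \eqref{micro}, and finally \eqref{normal} and \eqref{chi}:
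\begin{align*}
\int\frac{\phi^\perp}\e\,2Q(M\chi,M\chi)\,dv&=-\frac1\e\int M\chi^2L_M^*\phi^\perp\,dv=\int M\chi^2\,\T\phi\,dv+O(\delta_0|\Phi|_0)\\
&=\frac83\xi_1+O\big(|\Phi^\flat|_0+\delta_0|\Phi|_0\big).
\end{align*}
By \eqref{normal} again, $(N\cdot\xi)\xi_1=|\xi|^2+O(\mathcal E)$. Therefore
\begin{equation}\label{Td}
J\le-\frac83a\omega|\xi|^2+C\omega\mathcal E+C_U\e\mathcal H .
\end{equation}

\subsubsection{Conclusion}
Multiply \eqref{I2} by $\e$, add \eqref{I1}--\eqref{Td}, and use $\omega\le C\delta_0^2$. We obtain
\begin{align*}
\e\,\mathcal I[W]\le{}&-c|\Phi^\perp|_0^2-c\,\omega^{3/2}|\Phi|_1^2+\e\big(C_U\mathcal H-c|\Phi|_2^2\big)\\
&+\omega\big\{-c|\xi|^2-c\Lambda|\Phi^\flat|_0^2+C|\Phi^\flat|_0|\Phi|_0+C\Lambda\delta_0|\Phi|_0^2\big\}\\
&+C\Lambda\omega|\Phi^\perp|_0|\Phi|_0+C\omega|\Phi^\perp|_0|\Phi|_1 .
\end{align*}
The constants $c,C$ are absolute and do not depend on $\Lambda$. Fix $\Lambda$ large, and then $\delta_0$ small, so that the expression in braces is at most $-c|\Phi|_0^2$. The last line is bounded by
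\[
C\Lambda\omega^{1/2}\big(|\Phi^\perp|_0^2+\omega|\Phi|_0^2\big)+C\omega^{1/4}\big(|\Phi^\perp|_0^2+\omega^{3/2}|\Phi|_1^2\big),
\]
and it is absorbed after a last decrease of $\delta_0$. We are left with $\mathcal I[W]\le C_U\mathcal H-c|\Phi|_2^2$. The lemma follows from \eqref{split}. \qed

\subsection{Proof of Proposition \ref{ape}}
Let $D$ be the quantity in parentheses in \eqref{ape-est}. If $\phi$ solves \eqref{adj}, then
\[
\iint g(t_1)\phi_1\,dvdx=\iint g(0)\phi(0)\,dvdx+\int_0^{t_1}\!\!\iint R\phi\,dvdxdt .
\]
Since $|g(0)|+|R|\le2D\jv m$, Lemma \ref{adjest} gives
\begin{equation}\label{weak}
\Big|\iint g(t_1)\phi_1\,dvdx\Big|\le C_{U,r}\,\e^{-3/2}D\big(\|\phi_1\|_{L^2}+\e\|\nabla_x\phi_1\|_{L^2}\big).
\end{equation}

We pass from \eqref{weak} to a pointwise bound by iterating Duhamel's formula twice, as in Guo \cite{Gu}. Put $h=g/m$, $H=\sup_t\|g(t)\|$ and $\mathsf K=m^{-1}K_Fm$. Define
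\[
\mathsf Jh(t,x,v)=\int_0^{t/\e}E(\tau;t,x,v)\,h(t-\e\tau,x-\e\tau v,v)\,d\tau,
\]
where
\[
E=\exp\Big(-\int_0^\tau\nu_F(t-\e\tau',x-\e\tau'v,v)\,d\tau'\Big)\le e^{-c_U\jv\tau}.
\]
Then $h=\mathsf J\mathsf Kh+O_U(D)$.

Let $\eta>0$. Multiply the kernel of $\mathsf K$ by a smooth cutoff supported in $\{|v|,|v'|\le r,\ |v-v'|\ge1/r\}$. Call the new kernel $k^0$ and the new operator $\mathsf K^0$. By Lemma \ref{coll}(iii), for $r$ large the operator $\mathsf J(\mathsf K-\mathsf K^0)$ has norm at most $\eta$ on $L^\infty$. The norm of $\mathsf J\mathsf K^0$ is bounded independently of $r$. Hence
\[
h=\mathsf J\big(\mathsf K^0\mathsf J\mathsf K^0h\big)+O_U(D+\eta H).
\]
In the inner $\mathsf J$ we restrict $\tau$ to $[1/r_1,r_1]$. For $r_1$ large this costs another error $\eta H$. It remains to bound, for such $\tau$ and for $t_1=t-\e\tau\ge0$,
\[
\iint k^0(t,x,v,v')\,E(\tau;t,x,v')\,k^0(t_1,x-\e\tau v',v',v'')\,h(t_1,x-\e\tau v',v'')\,dv'dv'' .
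\]

By \eqref{carleman} and \eqref{res}, the functions $k^0$, $\nabla_{v,v'}k^0$, $\e\nabla_xk^0$, $E$ and $\nabla_vE$ are bounded on this range, uniformly in $\e$. Change variables from $v'$ to $x'=x-\e\tau v'$. The integral becomes $\iint g(t_1)\phi_1\,dv''dx'$, where $\phi_1$ is smooth, is supported in $\{|x'-x|\le rr_1\e,\ |v''|\le r\}$, and satisfies
\[
|\phi_1|+\e|\nabla_{x'}\phi_1|\le C_{U,\eta}\,\e^{-3}.
\]
Thus $\|\phi_1\|_{L^2}+\e\|\nabla\phi_1\|_{L^2}\le C_{U,\eta}\e^{-3/2}$, and \eqref{weak} yields
\[
H\le C_{U,\eta}\,\e^{-3}D+C_U\eta H .
\]
Choosing $\eta$ small proves \eqref{ape-est}. This completes the proof of Proposition \ref{ape}, and hence of Theorem \ref{mt}. \qed

\begin{thebibliography}{99}

\bibitem{BS} S. Benzoni-Gavage and D. Serre, \emph{Multidimensional hyperbolic partial differential equations: first-order systems and applications}, Oxford University Press, 2007.

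\bibitem{Ca} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. \textbf{33} (1980), 651--666.

\bibitem{CN} R. E. Caflisch and B. Nicolaenko, \emph{Shock profile solutions of the Boltzmann equation}, Comm. Math. Phys. \textbf{86} (1982), 161--194.

\bibitem{CCVW} G. Chen, J. Cheng, A. F. Vasseur and Y. Wang, \emph{Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier--Stokes equations}, arXiv:2610.10341.

\bibitem{CKK} M. Choe, M.-J. Kang and C. Kim, \emph{Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks}, arXiv:2605.24392.

\bibitem{DX} D. Deng and L. Xu, \emph{Nonlinear stability of planar shock waves for the 3-D Boltzmann equation}, arXiv preprint, February 2024.

\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.

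\bibitem{Gl} R. T. Glassey, \emph{The Cauchy problem in kinetic theory}, SIAM, 1996.

\bibitem{Go} J. Goodman, \emph{Nonlinear asymptotic stability of viscous shock profiles for conservation laws}, Arch. Rational Mech. Anal. \textbf{95} (1986), 325--344.

\bibitem{GX} J. Goodman and Z. Xin, \emph{Viscous limits for piecewise smooth solutions to systems of conservation laws}, Arch. Rational Mech. Anal. \textbf{121} (1992), 235--265.

\bibitem{GMWZ1} O. Gu\`es, G. M\'etivier, M. Williams and K. Zumbrun, \emph{Existence and stability of multidimensional shock fronts in the vanishing viscosity limit}, Arch. Ration. Mech. Anal. \textbf{175} (2005), 151--244.

\bibitem{GMWZ2} O. Gu\`es, G. M\'etivier, M. Williams and K. Zumbrun, \emph{Navier--Stokes regularization of multidimensional Euler shocks}, Ann. Sci. \'Ecole Norm. Sup. \textbf{39} (2006), 75--175.

\bibitem{GW} O. Gu\`es and M. Williams, \emph{Curved shocks as viscous limits: a boundary problem approach}, Indiana Univ. Math. J. \textbf{51} (2002), 421--450.

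\bibitem{Gu} Y. Guo, \emph{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Ration. Mech. Anal. \textbf{197} (2010), 713--809.

\bibitem{GJJ} Y. Guo, J. Jang and N. Jiang, \emph{Local Hilbert expansion for the Boltzmann equation}, Kinet. Relat. Models \textbf{2} (2009), 205--214.

\bibitem{HWWY} F. Huang, Y. Wang, Y. Wang and T. Yang, \emph{The limit of the Boltzmann equation to the Euler equations for Riemann problems}, SIAM J. Math. Anal. \textbf{45} (2013), 1741--1811.

\bibitem{HX} F. Huang and L. Xu, \emph{Nonlinear stability of planar shock waves for the Navier--Stokes--Fourier equations in $\R^3$}, arXiv:2611.11383.

\bibitem{KV} M.-J. Kang and A. F. Vasseur, \emph{Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system}, J. Eur. Math. Soc. \textbf{23} (2021), 585--638.

\bibitem{LYY} T.-P. Liu, T. Yang and S.-H. Yu, \emph{Energy method for Boltzmann equation}, Phys. D \textbf{188} (2004), 178--192.

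\bibitem{LY1} T.-P. Liu and S.-H. Yu, \emph{Boltzmann equation: micro-macro decompositions and positivity of shock profiles}, Comm. Math. Phys. \textbf{246} (2004), 133--179.

\bibitem{LY2} T.-P. Liu and S.-H. Yu, \emph{Invariant manifolds for steady Boltzmann flows and applications}, Arch. Ration. Mech. Anal. \textbf{209} (2013), 869--997.

\bibitem{Ma1} A. Majda, \emph{The stability of multi-dimensional shock fronts}, Mem. Amer. Math. Soc. \textbf{41} (1983), no. 275.

\bibitem{Ma2} A. Majda, \emph{The existence of multi-dimensional shock fronts}, Mem. Amer. Math. Soc. \textbf{43} (1983), no. 281.

\bibitem{Me} G. M\'etivier, \emph{Stability of multidimensional shocks}, in: Advances in the theory of shock waves, Birkh\"auser, 2001, 25--103.

\bibitem{MZ} G. M\'etivier and K. Zumbrun, \emph{Existence and sharp localization in velocity of small-amplitude Boltzmann shocks}, Kinet. Relat. Models \textbf{2} (2009), 667--705.

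\bibitem{MS} H. M. Mott-Smith, \emph{The solution of the Boltzmann equation for a shock wave}, Phys. Rev. \textbf{82} (1951), 885--892.

\bibitem{Ni} T. Nishida, \emph{Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation}, Comm. Math. Phys. \textbf{61} (1978), 119--148.

\bibitem{Ta} E. Tadmor, \emph{Local error estimates for discontinuous solutions of nonlinear hyperbolic equations}, SIAM J. Numer. Anal. \textbf{28} (1991), 891--906.

\bibitem{Yu1} S.-H. Yu, \emph{Hydrodynamic limits with shock waves of the Boltzmann equation}, Comm. Pure Appl. Math. \textbf{58} (2005), 409--443.

\bibitem{Yu2} S.-H. Yu, \emph{Nonlinear wave propagations over a Boltzmann shock profile}, J. Amer. Math. Soc. \textbf{23} (2010), 1041--1118.

\end{thebibliography}

\end{document}
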